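\documentclass[aps,pre,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\def\eps{\varepsilon}
\def\ph{\varphi}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\D{\mathcal D}
\def\E{\mathcal E}
\def\br{\bar\rho}
\begin{document}

\title{A KAM Theorem with Optimal Threshold for Quadratic Hamiltonians
with Definite Twist of Any Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a KAM theorem for analytic Hamiltonians that are quadratic in the
actions, with a twist that may be degenerate but has a definite sign. For
two degrees of freedom, a torus with diophantine constant $\sigma$ survives
every perturbation of size $\eps\le c\,\sigma^{-1}$, whereas the classical
condition is $\eps\le c\,\sigma^{-2}$. For $d$ degrees of freedom, the
frequencies that can be lost have measure $O(\eps^{d/(2d-2)})$ instead of
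$O(\eps^{1/2})$. No genericity is assumed, and examples show that both
exponents are optimal. The results extend to convex nearly integrable systems.
\end{abstract}

\maketitle

\section{Introduction}

According to the KAM theorem \cite{kolmogorov,arnold,moser}, an invariant
torus of an analytic Hamiltonian system with twist survives small
perturbations when its frequency vector $\omega\in\R^d$ is diophantine:
\begin{equation}\label{dio}
|\omega\cdot\nu|^{-1}\le\sigma|\nu|^\tau,\qquad \nu\in\Z^d\setminus\{0\},
\end{equation}
with $\tau>d-1$. The admissible size $\eps$ of the perturbation decreases as
$\sigma$ grows, and the rate of this decrease decides how many tori of a
given system the theorem reaches. This rate is the subject of the present paper.

Let $d\ge2$, and let $\Omega$ be a real $d\times r$ matrix of rank $r\ge1$,
with entries of modulus at most one. We study the Hamiltonians
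\begin{equation}\label{ham}
H(A,\ph)=\omega\cdot A+\tfrac12\,p\cdot m(\ph)p+g(\ph)\cdot p+f(\ph)
+h_1(\ph,p),\qquad p=\Omega^TA,
\end{equation}
where $(A,\ph)\in\R^d\times\T^d$, $\T=\R/2\pi\Z$, and $m$ is a symmetric
$r\times r$ matrix. For $h_1=0$, the case $r=d$ is Thirring's family
\cite{thirring}, and the case $r=1$ is the family with degenerate twist of
Chandre and Jauslin \cite{cj}. The small remainder $h_1$ serves only to
include systems that are not quadratic.

By a \emph{KAM torus of frequency $\omega$} we mean an invariant graph
$A=A_0+\partial S(\ph)$ on which a diffeomorphism $\ph'=\ph+\Omega Y(\ph)$
conjugates the motion to $\dot\ph'=\omega$, with $S$ and $Y$ real analytic
on $\T^d$. When $h_1=0$, such a torus yields an analytic canonical
transformation that brings $H$ to the form (\ref{ham}) with $g=0$ and $f$
constant (Sec.~\ref{sec:gen}). This is the normal form obtained in
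Ref.~\cite{cj}.

The threshold of Ref.~\cite{cj} is proportional to $\sigma^{-3}$. The best
general threshold known to us is proportional to $\sigma^{-2}$
\cite{neishtadt81,poschel82,villanueva,bcprimary}. It leaves out a set of
frequencies of measure $O(\sqrt\eps)$. In phase space the order $\sqrt\eps$
cannot be improved, as the oscillation zone of a pendulum shows. In
frequency space, however, the pendulum is no obstruction: its rotations
realize every nonzero frequency.

Several works have looked at tori close to such zones. The closest to ours
is that of Treschev and Zubelevich \cite{tz}, who estimated, for two degrees
of freedom, the jump of the frequency across a given resonance zone. For the
standard map, Carletti and Laskar \cite{cl} found that the breakup threshold
vanishes linearly with the rotation number, using an interpolating
Hamiltonian and numerical computations; see also
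Refs.~\cite{moussa,bg}. The phase-space measure of the tori near simple
resonances was estimated, for generic perturbations, by Medvedev, Neishtadt
and Treschev \cite{mnt} and by Biasco and Chierchia \cite{bc2,bcsingular}.
These results concern a fixed resonance, a particular model, or a large set
of tori whose frequencies are not prescribed. Another line of work
\cite{bounemoura,ac} asks which frequencies have a positive threshold at all.

Here we prescribe the frequency, allow every perturbation of a given size,
and pass the threshold $\sigma^{-2}$ uniformly over all resonances. The
mechanism is easy to describe for $d=2$. Let $\delta$ be a small divisor of
low order. Averaging leaves an integrable resonant system and a remainder of
size $e^{-c/\sqrt\eps}$. If the twist is definite, the resonant system has a
torus of frequency $\omega$ however small $\delta$ is. The coordinates
adapted to this torus are distorted by a factor of order at most
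$e^{C\sqrt\eps/\delta}$. The remainder is negligible against this
distortion as soon as $\eps\le c\,\delta$. We bound the distortion by a
maximum principle, which needs no information on the critical points of the
resonant potential. This is why no genericity assumption appears.

We use the following notations. For any vector, $|z|=\sum_i|z_i|$. The strip
$\D_\rho$ is defined by $\max_i|\mathrm{Im}\,\ph_i|\le\rho$, and
$\|\cdot\|_\rho$ is the supremum on $\D_\rho$ of the moduli of all
components. Mean values over $\T^d$ are written $\langle\cdot\rangle$. We put
$\partial=\partial/\partial\ph$, $D=\Omega^T\partial$ and
$\log^+=\max(\log,0)$. Subscripts $x$, $p$, $I$ denote derivatives. The
letters $C$ and $c$ stand for large and small positive constants, which may
change from line to line. Unless stated otherwise, they depend only on $d$,
$\tau$, and the numbers $\rho$, $\Gamma$ below.

Section~\ref{sec:gen} describes the canonical transformations,
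Sec.~\ref{sec:est} estimates them, and Sec.~\ref{sec:conv} completes the
proof of the following criterion. Its consequences are derived in
Sec.~\ref{sec:arith}, and their optimality in Sec.~\ref{sec:break}.

\begin{theorem}\label{t1}
There is a constant $C_0=C_0(d,\tau,\rho,\Gamma)\ge1$ with the following
property. Let $H$ be a real analytic Hamiltonian of the form (\ref{ham}),
let $\eps>0$ and $\mu=\sqrt\eps$, and suppose that

$(i)$ $\omega$ satisfies (\ref{dio});

$(ii)$ $\|m\|_\rho\le\Gamma$, and $m(\ph)\ge\Gamma^{-1}$ for real $\ph$;

$(iii)$ $\|f\|_\rho\le\eps$, $\|g\|_\rho\le\mu$, and $|h_1|\le\eps/C_0$ on the
complex domain $\D_\rho\times\{|p|\le C_0\mu\}$;

$(iv)$ for some $\nu_0\in\Z^d\setminus\{0\}$ and all
$\nu\in\Z^d\setminus\Z\nu_0$,
\begin{equation}\label{crit}
|\nu|+\frac{|\omega\cdot\nu|}{\mu}\ \ge\
C_0\left(1+\log^+(\sigma\mu)
+\frac{\mu\,e^{-\rho|\nu_0|/8}}{|\omega\cdot\nu_0|}\right).
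\end{equation}
Then $H$ has a KAM torus of frequency $\omega$.
\end{theorem}

\begin{theorem}\label{t2}
Suppose $(i)$--$(iii)$. If $d=2$, then $H$ has a KAM torus of frequency
$\omega$ whenever
\begin{equation}\label{lin}
\eps\le c\,|\omega|\,\sigma^{-1}.
\end{equation}
For any $d$, assume that for some $\kappa>0$ and $\alpha,\beta\ge0$, all
linearly independent $\nu,\nu'\in\Z^d$ satisfy
\begin{equation}\label{pair}
|\nu'|\,|\omega\cdot\nu|+|\nu|\,|\omega\cdot\nu'|
\ge\kappa|\nu|^{-\alpha}|\nu'|^{-\beta}.
\end{equation}
Then the torus exists whenever
\begin{equation}\label{thr}
\eps\le c\,(\kappa\sigma)^{2/(\beta+2)}\,\sigma^{-2},
\end{equation}
where $c$ also depends on $\alpha$ and $\beta$.
\end{theorem}

\begin{theorem}\label{t3}
Take $\tau=d$, and let $\mathcal W\subset\R^d\setminus\{0\}$ be compact. For
$0<\eps\le1$ there is a set $\mathcal N_\eps\subset\mathcal W$ with
\[
\mathrm{meas}\,\mathcal N_\eps\le C(d,\rho,\Gamma,\mathcal W)\,\eps^{d/(2d-2)},
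\]
such that for each $\omega\in\mathcal W\setminus\mathcal N_\eps$, every
Hamiltonian (\ref{ham}) satisfying $(ii)$ and $(iii)$ has a KAM torus of
frequency $\omega$.
\end{theorem}

The last theorem is a converse to (\ref{crit}), for $\nu_0=(1,0,\dots,0)$
and $\nu=(0,k)$.

\begin{theorem}\label{t4}
Let $r=1$, $\Omega=(1,0,\dots,0)^T$, $m=1$, $g=h_1=0$, and
$\omega=(\delta,\hat\omega)$ with $\delta>0$. Let $k\in\Z^{d-1}$ satisfy
$|\hat\omega\cdot k|\ge\mu$. There are a constant $C_2=C_2(\rho)$ and a real
trigonometric polynomial $f$, independent of $\delta$, with
$\|f\|_\rho\le\mu^2$, such that $H$ has no KAM torus of frequency $\omega$ if
\begin{equation}\label{conv}
\frac\mu\delta\ \ge\ C_2\left(|k|+\frac{|\hat\omega\cdot k|}{\mu}\right).
\end{equation}
Consequently the bound (\ref{lin}), the bound (\ref{thr}) with $\beta=d-2$,
and the bound of Theorem~\ref{t3} are optimal up to constant factors.
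\end{theorem}

\emph{Remark 1.} Reference \cite{cj} assumes only $\langle m\rangle\ne0$,
but under that assumption (\ref{lin}) is false. Take $\Omega=(1,0)^T$,
$\omega=(\delta,1)$ with $\delta$ irrational, $m=1+2\cos\ph_1$, $g=h_1=0$ and
$f=\eps m$. The first integral $\delta p+\frac12mp^2+f$ has a constant value
$E$ on a KAM torus, so that $\delta^2+2mE-2\eps m^2\ge0$ for every $\ph_1$.
Adding these inequalities at $m=1$ and $m=-1$ gives $2\eps\le\delta^2$.
A negative definite $m$ is allowed, as one sees by passing to $-H(-A,\ph)$.
Unlike Ref.~\cite{cj}, we do not keep a fixed strip of analyticity for the torus.

\emph{Remark 2.} Let $H_0(I)+\eps P(I,\ph)$ be analytic, with $|P|\le1$ on a
complex neighborhood and $\partial^2H_0$ positive definite. Expansion at a
point where $\partial H_0/\partial I=\omega$ gives (\ref{ham}) with
$\Omega$ the identity, $g=0$, and $h_1=O(\eps^{3/2})$ for $|p|\le C_0\mu$.
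Theorems \ref{t1}--\ref{t3} therefore apply for small $\eps$.

\section{The generating functions and the transformed Hamiltonians}
\label{sec:gen}

Replacing $H$ by $\mu^{-2}H(\mu A,\ph)$ only changes the unit of time. It
replaces $(\omega,\sigma,\kappa,\mu)$ by $(\omega/\mu,\sigma\mu,\kappa/\mu,1)$
and preserves the hypotheses. \emph{Until the end of Sec.~\ref{sec:conv} we
take $\mu=1$.} We write $H=\omega\cdot A+h(\ph,p)$ and $h=h_0+h_1$, where
$h_0$ is the quadratic polynomial in (\ref{ham}). Thus $h$ is of order one,
and we must not use any upper bound on $|\omega|$.

As in Refs.~\cite{kolmogorov,thirring,cj}, we use generating functions that
are affine in the new actions:
\begin{equation}\label{gen}
F(A',\ph)=(A'+A_0)\cdot\ph+Y(\ph)\cdot p'+S(\ph),\qquad p'=\Omega^TA'.
\end{equation}
They give $A=A'+A_0+\partial S+\partial(Y\cdot p')$ and
\begin{equation}\label{tr}
\ph'=\ph+\Omega Y,\qquad p=b+Jp',\qquad b=\Omega^TA_0+DS,\qquad
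J_{ij}=\delta_{ij}+D_iY_j .
\end{equation}
In terms of the new actions and the old angles, the Hamiltonian becomes
$\omega\cdot A'+\tilde h$, with
\begin{equation}\label{new}
\tilde h(\ph,p')=\omega\cdot(A_0+\partial S)+(\omega\cdot\partial Y)\cdot p'
+h(\ph,b+Jp').
\end{equation}
If $(A_0,S,Y)$ describes a KAM torus, then $A'=0$ is invariant and carries
the motion $\dot\ph'=\omega$. Since $\Omega$ is injective, this means that
$\tilde h=\mathrm{const}+O(|p'|^2)$. If $h$ is quadratic in $p$, then
$\tilde h$ is quadratic in $p'$, and we obtain the normal form mentioned in
the Introduction.

The construction has three stages. We first average out the harmonics
outside $\Z\nu_0$. We then apply one transformation (\ref{gen}), in general
far from the identity, which solves the resonant system exactly. Finally we
iterate transformations (\ref{gen}) that are close to the identity.

The constants are fixed in the following order: a radius $R=R(d,\Gamma)$
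(Lemma~\ref{l2}), then a number $\Lambda\ge1$ (Lemma~\ref{l1}), and finally
$C_0$, which is taken as large as needed. In Secs.~\ref{sec:est} and
\ref{sec:conv}, the constants $C$ and $c$ do not depend on $C_0$.

Choose the sign of $\nu_0$ so that $\omega\cdot\nu_0>0$, and put
\begin{equation}\label{not}
\br=\rho/8,\quad q=|\nu_0|,\quad \delta=\omega\cdot\nu_0,\quad
\lambda=e^{-\br q},\quad w=\Omega^T\nu_0,\quad x=\nu_0\cdot\ph .
\end{equation}
Let $G\ge1$ be the expression in parentheses in (\ref{crit}), and let
$K=C_0G/(1+\Lambda)\ge1$. Then
\begin{gather}
|\omega\cdot\nu|\ge\Lambda K\quad\text{for }|\nu|\le K,\ \nu\notin\Z\nu_0,
\label{nr}\\
\sigma\le e^G,\qquad \lambda/\delta\le G,\qquad q\le K. \label{facts}
\end{gather}
Only $q\le K$ needs a comment. If $q>K$, the bound (\ref{nr}) holds for all
$0<|\nu|\le K$. In that case we keep $G$ and $K$, and replace $\nu_0$ by
$\pm(1,0,\dots,0)$. The new $\delta$ is at least $\Lambda K\ge1$, so that
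(\ref{nr}) and (\ref{facts}) both hold.

\section{Estimates on the first two transformations}
\label{sec:est}

\subsection{Estimate on the averaged Hamiltonian}

Let $B_s$ be the complex $s$-neighborhood of the real ball $|p|\le R+2$. For
$X=\sum_\nu X_\nu(p)e^{i\nu\cdot\ph}$ we set
\[
|X|_s=\sum_\nu e^{s|\nu|}\sup_{B_s}|X_\nu|,\qquad
|\nabla X|_s=\sum_{j=1}^r\big(|D_jX|_s+|X_{p_j}|_s\big).
\]
The norm $|\cdot|_s$ is submultiplicative and dominates the supremum on
$\D_s\times B_s$. The Poisson bracket of two functions of $(\ph,p)$ is again
such a function: $\{X,\chi\}=DX\cdot\chi_p-X_p\cdot D\chi$. We have
\begin{equation}\label{cauchy}
|\{X,\chi\}|_s\le|\nabla X|_s|\nabla\chi|_s,\qquad
|\nabla X|_{s-t}\le2r\,t^{-1}|X|_s .
\end{equation}
The part of $X$ with harmonics in $\Z\nu_0$ is denoted by $\bar X$. By $(ii)$
and $(iii)$, $|h|_{6\br}\le C$.

The following lemma is the classical resonant normal form
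\cite{neishtadt84,poschel93}. We include its proof, since we need it within
the class of functions of $(\ph,p)$.

\begin{lemma}\label{l1}
If $\Lambda$ is a large enough constant, there is a real analytic canonical
transformation $\Phi$, defined for $(\ph,p)\in\D_{3\br}\times B_{3\br}$, such that
\[
H\circ\Phi=\omega\cdot A+Z+W,\qquad Z=\bar Z,\qquad
|Z-\bar h|_{3\br}\le C/K,\qquad |W|_{3\br}\le Ce^{-cK}.
\]
It acts on the variables $(\ph,p)$, displaces them by at most $C/K$, and
displaces $\ph$ along the range of $\Omega$.
\end{lemma}

\emph{Proof:} Start from a Hamiltonian $\omega\cdot A+Z+W$ with $Z=\bar Z$.
Split $W=\bar W+W^<+W^>$, where $W^<$ and $W^>$ contain the harmonics outside
$\Z\nu_0$ with $|\nu|\le K$ and $|\nu|>K$, respectively. Solve
$\omega\cdot\partial\chi=W^<$ with $\langle\chi\rangle=0$. By (\ref{nr}) and
(\ref{cauchy}),
\[
\vartheta:=|\nabla\chi|_{s-t}\le\frac{2r|W|_s}{\Lambda Kt}.
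\]
Assume that $4er\vartheta\le t$. The time-one map of $\chi$ displaces $p$ and
each angle by at most $\vartheta$, and so it maps $\D_{s-2t}\times B_{s-2t}$
into $\D_{s-t}\times B_{s-t}$. Put $\mathcal L=\{\cdot,\chi\}$. Applying
(\ref{cauchy}) with $n-1$ equal losses of width gives
\[
\frac1{n!}|\mathcal L^nX|_{s-2t}\le
\Big(\frac{2er\vartheta}{t}\Big)^{n-1}\vartheta|\nabla X|_{s-t}
\le2^{1-n}\vartheta|\nabla X|_{s-t}.
\]
The transformed Hamiltonian is $\omega\cdot A+Z_++W_+$, with $Z_+=Z+\bar W$ and
\[
W_+=W^>+\sum_{n\ge1}\left(\frac{\mathcal L^n(Z+W)}{n!}
-\frac{\mathcal L^nW^<}{(n+1)!}\right).
\]
Therefore
\begin{align}
|W_+|_{s-2t}&\le\left[e^{-2Kt}+\frac{C}{\Lambda Kt}
\Big(|\nabla Z|_{s-t}+\frac{|W|_s}{t}\Big)\right]|W|_s,\label{step1}\\
|\nabla Z_+|_{s-2t}&\le|\nabla Z|_{s-t}+2r\,t^{-1}|W|_s.\label{step2}
\end{align}
We make a first step with $Z=0$, $W=h$, $s=6\br$ and $t=\br$. It gives
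$Z_1=\bar h$, $|\nabla Z_1|_{4\br}\le C$ and $|W_1|_{4\br}\le C/K$, with $C$
independent of $\Lambda$. We continue with $\lfloor\br K/2\rfloor$ steps in
which $t=1/K$. As long as each step halves the norm of $W$, the bound
(\ref{step2}) keeps $|\nabla Z|+K|W|$ below a constant independent of
$\Lambda$. For large $\Lambda$, the condition $4er\vartheta\le t$ then holds
at the next step, and the bracket in (\ref{step1}) is at most
$e^{-2}+C/\Lambda\le1/2$. This closes the induction. The increments of $Z$
after the first step, and all the displacements, add up to at most $C/K$.
$\Box$

\subsection{Estimate on the resonant motion}

We regard $Z$ as a function of $(x,p)$. Its $j$th harmonic in $x$ is bounded
by $Ce^{-3\br q|j|}$ on $B_{3\br}$. Hence, for real $x$ and real $|p|\le R+2$,
\begin{equation}\label{zx}
|Z_{xx}|+|Z_{xp}|\le Ce^{-3\br q}\le C(\lambda/q)^2 .
\end{equation}
The next lemma is the main step. It contains no smallness condition relating
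$Z$ to $\delta$.

\begin{lemma}\label{l2}
For a suitable $R=R(d,\Gamma)$, there are $a\in\R^r$, $E\in\R$ with
$|E|\le C$, and a smooth $2\pi$-periodic function $I(x)$, such that
\[
u(x)=a+wI(x),\qquad v(x)=\delta+w\cdot Z_p(x,u(x))
\]
satisfy $|u|\le R$, $v>0$, and
\begin{gather}
\delta I(x)+Z(x,u(x))=E,\qquad
\int_0^{2\pi}\frac{Z_p(x,u(x))}{v(x)}\,dx=0,\label{hj}\\
|u_x|\le C\lambda/q,\qquad |\log(v/\delta)|\le C\lambda/\delta.\label{dist}
\end{gather}
\end{lemma}

\emph{Proof:} The function $\bar h_0$ is the average of the translates of
$h_0$ over the subgroup $\{\ph\in\T^d:\nu_0\cdot\ph\in2\pi\Z\}$. It therefore
inherits the bounds $(ii)$ and $(iii)$. Let $\zeta(p)$ be smooth, equal to one
for $|p|\le R+1$ and to zero for $|p|\ge R+2$. We set
$\hat Z=\bar h_0+\zeta\,(Z-\bar h_0)$. Since
$|Z-\bar h_0|_{3\br}\le C/K+C/C_0$, we have for large $C_0$, on all of
$\T\times\R^r$,
\begin{equation}\label{convex}
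(2\Gamma)^{-1}\le\hat Z_{pp}\le2r\Gamma,\qquad
|\hat Z(x,0)|+|\hat Z_p(x,0)|\le2r+2 .
\end{equation}
Until $R$ is fixed below, all our estimates use only (\ref{convex}), so that
their constants depend only on $d$ and $\Gamma$.

\emph{A periodic orbit.} Let $\ell(x,y)$ be the Legendre transform of $\hat Z$
with respect to $p$. It is smooth, uniformly convex in $y$, and a quadratic
polynomial in $y$ for large $|y|$. Put $T=2\pi/\delta$, and minimize
\[
\int_0^T\ell(\delta t+w\cdot\xi,\dot\xi)\,dt
\]
over $T$-periodic curves $\xi:\R\to\R^r$ of class $H^1$. The functional is
coercive in $\dot\xi$, and it depends on $\xi(0)$ only through $w\cdot\xi(0)$
modulo $2\pi$. The direct method gives a minimizer, which is a smooth periodic
solution of the Euler--Lagrange equation. With $x=\delta t+w\cdot\xi$ and
$p=(\partial\ell/\partial y)(x,\dot\xi)$, this equation reads
\[
\dot\xi=\hat Z_p(x,p),\qquad \dot p=-w\hat Z_x(x,p).
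\]
Comparison with $\xi=0$ gives a time $t_0$ with $|\dot\xi(t_0)|\le C$. Thus
$a=p(t_0)$ and $E=\hat Z(x(t_0),a)$ are bounded by $C$. Put
$I(t)=-\int_{t_0}^t\hat Z_x\,dt$. Then $p=a+wI$, and $(x,I)$ is an orbit of
energy $E$ of the Hamiltonian with one degree of freedom
\[
\mathcal H(x,I)=\delta I+\hat Z(x,a+wI).
\]
It satisfies $x(t+T)=x(t)+2\pi$.

\emph{The orbit is a graph.} Suppose that $\dot x=\mathcal H_I$ vanishes at a
point $(x_1,I_1)$ of the orbit. Then $w\ne0$, and $\mathcal H$ is uniformly
convex in $I$. The smooth function $\min_I\mathcal H(x,I)$ equals $E$ at
$x_1$. It is nowhere larger than $E$, because the orbit passes above every
$x$. Its derivative at $x_1$, which is $\mathcal H_x(x_1,I_1)$, must vanish.
The point is then an equilibrium, which is impossible. Hence $\dot x>0$. By
convexity, the equation $\mathcal H(x,I)=E$ has at most one root with
$\mathcal H_I>0$. Along the orbit, $I$ is therefore a smooth $2\pi$-periodic
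function of $x$.

\emph{The bound on $u$.} Where $I\ge0$, we have $\hat Z(x,u)\le E$, so
$|u|\le C$. Where $I<0$, convexity and $\mathcal H_I>0$ give
\[
\hat Z(x,a)=\mathcal H(x,0)\ge E+c|wI|^2,
\]
and again $|u|\le C$. We define $R$ as this bound. Then $\hat Z=Z$ near the
orbit, and $\dot x=v(x)$. The first identity in (\ref{hj}) is the conservation
of energy. The integral in (\ref{hj}) equals $\int_0^T\dot\xi\,dt=0$.

\emph{The distortion.} Differentiating the first identity in (\ref{hj}) twice,
we find
\[
vI_{xx}+Z_{xx}+2Z_{xp}\cdot u_x+u_x\cdot Z_{pp}u_x=0 .
\]
At a maximum of $|I_x|$, which is also a maximum of $|u_x|$, we have
$I_{xx}=0$. There (\ref{zx}) and (\ref{convex}) give
$|u_x|^2\le C(\lambda/q)^2(1+|u_x|)$, and so $|u_x|\le C\lambda/q$. Since
$|w|\le rq$, it follows that
\[
|v_x|=|w\cdot(Z_{xp}+Z_{pp}u_x)|\le C\lambda .
\]
Along the orbit, $\frac{d}{dt}\log v=v_x$. The time average of $v$ is
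$\delta$, so $v=\delta$ at some time. Integrating over at most one period, we
obtain $|\log(v/\delta)|\le C\lambda T$. $\Box$

\subsection{Estimate on the Hamiltonian in the adapted coordinates}
\label{sec:adapt}

Put $M=2Ke^G$. By (\ref{dio}), (\ref{facts}), (\ref{hj}) and (\ref{dist}),
\begin{equation}\label{poly}
\sigma,\ q,\ \delta^{-1},\ |I|,\ v/\delta,\ \delta/v\ \le M^C .
\end{equation}
Choose $A_*$ with $\Omega^TA_*=a$. We apply to $H\circ\Phi$ the transformation
(\ref{gen}) in which $S$ and $Y$ depend only on $x$, and
\[
A_0+\partial S=A_*+\nu_0I(x),\qquad
Y(x)=-\int_0^x\frac{Z_p(y,u(y))}{v(y)}\,dy .
\]
By (\ref{hj}), $Y$ is periodic. In (\ref{tr}) we have $b=u$ and $J=1+wY_x^T$,
and
\[
\det J=1+w\cdot Y_x=\delta/v>0 .
\]
Thus $x\mapsto x'=x+w\cdot Y(x)$ is a diffeomorphism of the circle. As
$x'=\nu_0\cdot\ph'$, the map $\ph\mapsto\ph'$ is a diffeomorphism of $\T^d$,
with inverse $\ph=\ph'-\Omega Y(x(x'))$. After subtraction of the constant
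$\omega\cdot A_*+E$, formula (\ref{new}) becomes
\begin{equation}\label{adapted}
\tilde h=\big[\delta Y_x\cdot p'+Z(x,u+Jp')-Z(x,u)\big]+W(\ph,u+Jp').
\end{equation}
At $p'=0$ the bracket vanishes, and so does its gradient
$\delta Y_x+J^TZ_p=vY_x+Z_p$. Its Hessian is $J^TZ_{pp}J$. For real angles
this is at least $M^{-C}$, because (\ref{poly}) bounds $J$ and $1/\det J$ by $M^C$.

These objects extend to a complex domain of size $M^{-C}$. Indeed,
$I+\delta^{-1}Z(x,a+wI)$ is holomorphic and bounded by $M^C$ on the bidisc of
radius $c/M$ around each real point $(x,I(x))$. Its derivative in $I$ at the
center is $v/\delta\ge M^{-C}$. By Cauchy's inequalities and the holomorphic
implicit function theorem, $I(x)$ extends to a strip of width $M^{-C}$, where
it is bounded by $M^C$. On a narrower strip of the same type,
$|v/\delta|\ge M^{-C}$, and $Y$, $\delta Y_x$ and $J$ are bounded by $M^C$. In
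the same way, the inverse function $x(x')$ extends to a strip of width
$M^{-C}$, with derivative at most $M^C$.

Write $\E_s=\D_s\times\{|p|\le s\}$. It follows that for some $N=M^C\ge M$, the
transformation maps $\E_{2/N}$ into $\D_{3\br}\times B_{3\br}$. Let
$h'(\ph',p')$ be the function (\ref{adapted}) in the new angles. Since
$K=C_0G/(1+\Lambda)$, we have for each fixed $C$
\begin{equation}\label{key}
M^Ce^{-cK}=\exp\big(C\log2K+CG-cK\big)\longrightarrow0
\quad\text{as }C_0\to\infty,
\end{equation}
uniformly in $G\ge1$. With the bound on $W$ in Lemma~\ref{l1}, and for large
$C_0$, we conclude that
\begin{equation}\label{ready}
\sup_{\E_{1/N}}|h'|\le N,\qquad \langle h'_{pp}(\cdot,0)\rangle\ge\frac1N,\qquad
\|h'(\cdot,0)\|_{1/N}+\|h'_p(\cdot,0)\|_{1/N}\le M^Ce^{-cK}.
\end{equation}

\section{Convergence of the iteration and existence of the torus}
\label{sec:conv}

We now need a KAM theorem whose threshold is polynomial in the data; the
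exponent is irrelevant. The proof is Kolmogorov's
\cite{kolmogorov,benettin}, arranged as in Refs.~\cite{thirring,cj}. We repeat
it because here $r$ is arbitrary and $h$ is not quadratic.

\begin{lemma}\label{l3}
There is $C_1=C_1(d,\tau)$ with the following property. Let $\omega$ satisfy
(\ref{dio}), and let $N\ge\max(2,\sigma)$. Let $h$ be real analytic and bounded
by $N$ on $\E_{1/N}$, with $\langle h_{pp}(\cdot,0)\rangle\ge1/N$. Suppose that
\[
V:=\|h(\cdot,0)-\langle h(\cdot,0)\rangle\|_{1/N}+\|h_p(\cdot,0)\|_{1/N}
\le N^{-C_1}.
\]
Then $\omega\cdot A+h$ has a KAM torus of frequency $\omega$. On this torus
$p$ is a function of $\ph\in\T^d$ of $C^1$ norm at most $N^CV$.
\end{lemma}

\emph{Proof:} We describe one step. Let $1/(2N)\le s\le1/N$ and
$0<t\le1/(4N)$; any power of $N$ is then absorbed in $t^{-C}$. Assume that
$|h|\le2N$ on $\E_s$. In this proof we write
\[
f=h(\cdot,0)-\langle h(\cdot,0)\rangle,\qquad g=h_p(\cdot,0),\qquad
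m=h_{pp}(\cdot,0),\qquad V=\|f\|_s+\|g\|_s,
\]
and we assume $\langle m\rangle\ge1/(2N)$. We determine $S$, $a$ and $Y$, in
this order, from
\[
\omega\cdot\partial S=-f,\qquad b=a+DS,\qquad\langle g+mb\rangle=0,\qquad
\omega\cdot\partial Y=-(g+mb),
\]
with $\langle S\rangle=0$ and $\langle Y\rangle=0$. We take
$A_0=\Omega(\Omega^T\Omega)^{-1}a$. On functions of zero mean, inverting
$\omega\cdot\partial$ with a loss of width $t$ costs a factor
$C\sigma t^{-\tau-d}$ (Ref.~\cite{cj}, Lemma~1). Hence $a$, $S$, $Y$ and their
derivatives up to second order are bounded by $t^{-C}V$ on $\D_{s-t/2}$.

If $V$ is below a sufficiently high power of $t$, the change of angles in
(\ref{tr}) can be inverted by contraction. We obtain a map
$(\ph',p')\mapsto(\ph,p)$ from $\E_{s-t}$ into $\E_{s-t/2}$, within $t^{-C}V$
of the identity in $C^1$. Dropping the constant $\omega\cdot A_0$ in
(\ref{new}), we have
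\[
\tilde h=-f-(g+mb)\cdot p'+h(\ph,b+Jp'),
\]
so that
\[
\tilde h(\ph,0)=\langle h(\cdot,0)\rangle+h(\ph,b)-h(\ph,0),\qquad
\tilde h_{p'}(\ph,0)=J^Th_p(\ph,b)-g-mb .
\]
By Taylor's formula and Cauchy's inequalities, the new error on $\D_{s-t}$ is
at most $t^{-C}V^2$. Moreover $h$ and $\langle m\rangle$ change by at most $t^{-C}V$.

Fix one exponent $C$ that is valid in all these statements. We iterate with
$t_n=2^{-n-2}/N$, $n\ge0$, and put $\eta_n=2^Ct_n^{-C}V_n$. Then
$\eta_{n+1}\le\eta_n^2$ and $\eta_0=(8N)^CV_0$. For large $C_1$, the sum
$\sum\eta_n\le2\eta_0$ is smaller than any prescribed power of $1/N$. The
assumptions on $h$ and $\langle m\rangle$ thus hold at every step.

The composed maps converge on $\E_{1/(2N)}$, and the limit is within $C\eta_0$
of the identity in $C^1$. The displacements of $A$ are summable as well,
locally uniformly, so the limit is an analytic canonical transformation. It
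displaces $\ph$ along the range of $\Omega$, and brings the Hamiltonian to the
form $\mathrm{const}+\omega\cdot A'+O(|p'|^2)$. The image of $A'=0$ is the
required torus. $\Box$

\medskip
\emph{Proof of Theorem \ref{t1}:} By (\ref{key}) and (\ref{ready}),
Lemma~\ref{l3} applies to $h'$ when $C_0$ is large. It gives an invariant
Lagrangian torus on which $p'=u_*(\ph')$, where the $C^1$ norm of $u_*$ is at
most $M^Ce^{-cK}$. In the coordinates of Lemma~\ref{l1}, this torus is a graph
over $\ph$, on which
\[
p=u(\nu_0\cdot\ph)+J\,u_*(\ph+\Omega Y).
\]
By (\ref{dist}) and (\ref{key}), this function is bounded by $R+1$, and its
first derivatives are bounded by $C\lambda+M^Ce^{-cK}\le C$. The large
distortion $M$ has disappeared from this bound.

By Cauchy's inequalities, the action of $\Phi$ on real $(\ph,p)$ is within
$C/K$ of the identity in $C^1$. The original angles, restricted to the torus,
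therefore define an analytic map of $\T^d$ that is within $C/K$ of the
identity in $C^1$. For large $C_0$ it is a diffeomorphism. In the original
coordinates the torus is thus an analytic Lagrangian graph, that is, of the
form $A=A_0+\partial S$. Its motion is conjugate to $\dot\ph'=\omega$, and each
change of angles has been a displacement along the range of $\Omega$. It is a
KAM torus. $\Box$

\section{The threshold and the measure of the lost frequencies}
\label{sec:arith}

From now on $C_0$ is fixed, and constants may depend on it. We keep the
notations $q$, $\delta$, $\lambda$ of (\ref{not}), with $\mu$ arbitrary.

\begin{lemma}\label{l4}
Let $\omega$ satisfy (\ref{dio}), and put $Q=C_0(2+\log^+(\sigma\mu))$. If
$(iv)$ fails, there are linearly independent $\nu_0,\nu\in\Z^d$ such that
\begin{equation}\label{bad}
q\le Q,\quad \delta<\mu Q,\quad |\nu|<L,\quad |\omega\cdot\nu|<\mu L,
\qquad\text{where } L=Q+C_0\mu\lambda/\delta .
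\end{equation}
\end{lemma}

\emph{Proof:} If we had $|\omega\cdot\nu|\ge\mu Q$ for all $0<|\nu|\le Q$,
then $(iv)$ would hold with $\nu_0=(1,0,\dots,0)$. So there is a $\nu_0$ with
$q\le Q$ and $0<\delta<\mu Q$, and we can take it primitive. For this $\nu_0$,
some $\nu\notin\Z\nu_0$ violates (\ref{crit}), whose right-hand side is less
than $L$. $\Box$

\medskip
\emph{Proof of Theorem \ref{t2}:} We rescale to $\mu=1$. Condition (\ref{thr})
then reads $\sigma^{\beta+1}\le c\kappa$. Suppose that $(iv)$ fails, and take
$\nu_0,\nu$ from Lemma~\ref{l4}. The inequalities
$\sigma^{-1}Q^{-\tau}\le\delta<Q$ imply $\sigma\ge(2C_0)^{-\tau-1}$. Any fixed
power of $Q$ is therefore at most $C\sigma$. Using
$\delta^{-1}\le\sigma q^\tau$, we get
\[
q^{\alpha+1}L\le Q^{\alpha+2}+C_0\sigma q^{\alpha+1+\tau}e^{-\br q}\le C\sigma,
\qquad q^\alpha L\delta\le Q^\alpha(Q^2+C_0)\le C\sigma .
\]
In particular $L\le C\sigma$. Condition (\ref{pair}) for the pair
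$(\nu_0,\nu)$ gives
\[
\kappa\le q^\alpha L^\beta(L\delta+qL)\le C\sigma^{\beta+1}.
\]
This is a contradiction if $c$ is small. Hence $(iv)$ holds, and
Theorem~\ref{t1} applies.

For $d=2$, the vector $(\omega\cdot\nu)\nu'-(\omega\cdot\nu')\nu$ equals
$\det(\nu,\nu')\,(-\omega_2,\omega_1)$. Thus (\ref{pair}) always holds with
$\kappa=|\omega|$ and $\alpha=\beta=0$, and (\ref{thr}) becomes (\ref{lin}).
$\Box$

\medskip
\emph{Proof of Theorem \ref{t3}:} Here constants also depend on $\mathcal W$.
For $\tau=d$, the vectors of $\mathcal W$ that violate (\ref{dio}) have measure
at most $C/\sigma$. If $d=2$, we take $\sigma=c/\eps$ and apply (\ref{lin}).

Let $d\ge3$. We take $\sigma=1/\eps$, which discards a set of measure at most
$C\eps$. It remains to estimate the measure of the $\omega\in\mathcal W$ that
satisfy (\ref{bad}). For independent $\nu_0,\nu\in\Z^d$,
\begin{equation}\label{slab}
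\mathrm{meas}\{\omega\in\mathcal W:\ |\omega\cdot\nu_0|\le y_0,\
|\omega\cdot\nu|\le y\}\le\frac{Cy_0y}{|\nu_0\wedge\nu|},
\end{equation}
where $|\nu_0\wedge\nu|\ge1$ is the largest modulus of a $2\times2$ minor. The
vectors for which $L\le2Q$ therefore have measure at most
$C\mu^2Q^{2d+2}\le C\mu^{d/(d-1)}$.

If $L>2Q$, let $n$ be the power of two with $n/2<L\le n$. Then $q\le n$ and
$\delta\le4C_0\mu\lambda/n$. For fixed $\nu_0$ and $n$, this condition alone
defines a set of measure at most $C\mu\lambda/n$.

For a second bound, choose $i$ with $|\nu_{0,i}|$ maximal. Subtract from $\nu$
a multiple $j\nu_0$, with $|j|q\le Cn$, to obtain a vector $\nu'$ with
$|\nu'_i|\le|\nu_{0,i}|/2$. Then $|\nu'|\le Cn$ and
$|\omega\cdot\nu'|\le C\mu n$. Moreover
\[
|\nu_0\wedge\nu'|\ge|\nu'|/(2dq).
\]
This is clear if $|\nu'|\le dq$. Otherwise the largest component $\nu'_l$
exceeds $q$ in modulus, and the minor with indices $i,l$ is at least
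$|\nu'_l|/2$ in modulus. The sum of $1/|\nu'|$ over all possible $\nu'$ is at
most $Cqn^{d-2}$. By (\ref{slab}), the set belonging to $\nu_0$ and $n$ has
measure at most $Cq^2\lambda\mu^2n^{d-2}$.

Combining the two bounds, we find a total measure of at most
\[
C\sum_{\nu_0}q^2e^{-\br q}\sum_{n=1,2,4,\dots}
\min\big(\mu/n,\ \mu^2n^{d-2}\big)\le C\mu^{d/(d-1)} .
\]
In the last step the inner sum was split at $n=\mu^{-1/(d-1)}$ into two
geometric series. $\Box$

\section{Breakup of the torus: optimality of the estimates}
\label{sec:break}

The example is a pendulum with a small bump placed on its separatrix. It
follows the variational method of Mather \cite{mather}, used in the analytic
case by Forni \cite{forni}, Bessi \cite{bessi} and Wang \cite{wang}. The width
of the bump is chosen so as to match (\ref{crit}).

\medskip
\emph{Proof of Theorem \ref{t4}:} We rescale to $\mu=1$ and write
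$\ph=(x,\theta)$ and $\psi=k\cdot\theta$. We choose the sign of $k$ so that
$s=\hat\omega\cdot k\ge1$; thus $\dot\psi=s$. Let $L\ge1$ be a large constant,
and put
\[
n=\lceil Ls\rceil,\qquad \gamma=\tfrac12e^{-\rho/2},\qquad
\eta=\tfrac14e^{-\rho(|k|+n)},\qquad
P(y)=\left(\frac{\sin(ny/2)}{n\sin(y/2)}\right)^2 .
\]
We take $f=-U_0-U_1$, with
\[
U_0=2\gamma^2\sin^2(x/2),\qquad U_1=\eta\,(1-\cos\psi)\sin^2(x/2)\,P(x-\pi).
\]
The polynomial $P$ has degree $n-1$, and its Fourier coefficients are
nonnegative with sum one. Hence $\|f\|_\rho\le1$. Below, $C$ and $c$ depend
only on $\rho$. Suppose that (\ref{conv}) holds and that there is a KAM torus
$A=A_0+\partial S$. Let $v=\delta+A_1$ be the velocity $\dot x$ on it.

\emph{Reduction to two angles.} The function $H$ is constant on the torus. Let
$\tilde S$ and $\tilde v$ be obtained from $S$ and $v$ by a translation of
$\theta$ that preserves $\psi$ modulo $2\pi$. Then $H$ has the same constant
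value on $A=A_0+\partial\tilde S$. Subtracting the two equations gives, along
the orbits of the first torus,
\[
\frac{d}{dt}(S-\tilde S)=\tfrac12(v-\tilde v)^2 .
\]
These orbits are recurrent, so $v=\tilde v$. Thus $v$ depends only on
$(x,\psi)$, and we have a flow on $\T^2$ in which $x$ has mean velocity $\delta>0$.

\emph{The passage time.} The equation $\ddot x=-f_x$ has the solution
$x\equiv0$. By uniqueness $v(0,\psi)$ never vanishes, and so it is positive.
The return map to the circle $x=0$ is a circle homeomorphism, which advances
$\psi$ by $2\pi s/\delta$ on average. Each single advance differs from this
average by at most $2\pi$. Every passage from $x=0$ to $x=2\pi$ therefore takes
a time of at least $2\pi/\delta-2\pi\ge\pi/\delta$. Let $x(t)$,
$t_-\le t\le t_+$, be the passage with $x(0)=\psi(0)=\pi$.

\emph{The action.} An orbit on an invariant Lagrangian graph minimizes the
action among paths with the same endpoints, by the Hamilton--Jacobi equation
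and convexity in the velocity. For a path $y(t)$ from $0$ to $2\pi$, the action
$\int(\frac12\dot y^2+U_0+U_1)\,dt$ equals $8\gamma+\mathcal J[y]$, where
\[
\mathcal J[y]=\int_{t_-}^{t_+}
\Big[\tfrac12\big(\dot y-2\gamma\sin(y/2)\big)^2+U_1(y,\psi(t))\Big]dt .
\]
Choose a time $t_*$, within $\pi$ of the midpoint of $[t_-,t_+]$, with
$\psi(t_*)\in2\pi\Z$. On the separatrix $y(t_*+t)=4\arctan e^{\gamma t}$ the
square in $\mathcal J$ vanishes. There $\sin(y/2)=1/\cosh\gamma t$ and
$\sin((y-\pi)/2)=\tanh\gamma t$, so that
\[
\int U_1\,dt\le\frac{\eta}{n^2}\int_\R\frac{1-\cos st}{\sinh^2\gamma t}\,dt
\le\frac{\pi s\eta}{\gamma^2n^2}.
\]
We match the endpoints by adding affine functions of size $Ce^{-c/\delta}$ on
the two end intervals of length one. This increases $\mathcal J$ by at most
$Ce^{-c/\delta}$. By (\ref{conv}), that is less than $\eta/n^2$ if $C_2$ is
large in terms of $L$ and $\rho$. Since $x$ is minimizing,
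\begin{equation}\label{upper}
\mathcal J[x]\le C\eta/(Ln).
\end{equation}

On the other hand, the Cauchy--Schwarz inequality gives
\[
|x(t)-\pi|\le2\gamma|t|+\big(2|t|\,\mathcal J[x]\big)^{1/2}
\quad\text{on }[t_-,t_+].
\]
For large $L$, this is at most $1/n$ when $|t|\le1/(2n)$. In particular all
these times belong to $[t_-,t_+]$. At these times $|\psi-\pi|\le1/2$ as well,
and so $U_1\ge c\eta$. Hence $\mathcal J[x]\ge c\eta/n$, which contradicts
(\ref{upper}) for large $L$. There is no KAM torus.

\emph{Optimality of Theorem \ref{t2}.} Fix a badly approximable $\hat\omega$,
that is, $|\hat\omega\cdot k|\ge\kappa|k|^{2-d}$ for all $k\ne0$. For $d=2$ take
$\hat\omega=\kappa=1$. Constants may now depend on $d$, $\tau$ and $\hat\omega$.
For independent $\nu=(j,k)$ and $\nu'=(j',k')$,
\[
j'\,\omega\cdot\nu-j\,\omega\cdot\nu'=\hat\omega\cdot(j'k-jk').
\]
Unless $j=j'=0$, we have $0<|j'k-jk'|\le|\nu||\nu'|$. If $j=j'=0$, then
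$\omega\cdot\nu=\hat\omega\cdot k$. In both cases $\omega=(\delta,\hat\omega)$
satisfies (\ref{pair}) with $\alpha=\beta=d-2$, for every $\delta$.

For small $\mu$, put $K=(\kappa/\mu)^{1/(d-1)}$. Dirichlet's theorem gives $k$
with $0<|k|\le K$ and $|\hat\omega\cdot k|\le CK^{2-d}\le C\mu K$. Also
$|\hat\omega\cdot k|\ge\kappa K^{2-d}\ge\mu$. One perturbation of size $\mu^2$
thus destroys all the tori with
\[
0<\delta\le\delta_0:=c\mu^{d/(d-1)} .
\]
For large $\sigma$, the values $\delta\in(0,1)$ that violate (\ref{dio}) have
measure at most
\[
\sum_{j\ne0}\sum_k\frac{2}{\sigma|j|(|j|+|k|)^{\tau}}\le\frac C\sigma ,
\]
because $\tau>d-1$. Some destroyed frequency therefore satisfies (\ref{dio})
with $\sigma=2C/\delta_0$. For this frequency $\eps\le C\sigma^{-2+2/d}$. This
is the order of (\ref{thr}) for $\beta=d-2$, and of (\ref{lin}) for $d=2$.

\emph{Optimality of Theorem \ref{t3}.} Let $\mathcal W=\{1\le|\omega|\le3\}$
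and $K=\mu^{-1/(d-1)}$, and consider the vectors with $1\le|\hat\omega|\le2$.
Those with $|\hat\omega\cdot k|<\mu$ for some $0<|k|\le K$ have measure
$O(\mu K^{d-2})$, which tends to zero with $\mu$. For all the others,
Dirichlet's theorem again gives a perturbation that destroys the tori with
$0<\delta\le c\mu^{d/(d-1)}$. Any set $\mathcal N_\eps$ with the property stated
in Theorem~\ref{t3} thus has measure at least $c\,\eps^{d/(2d-2)}$ for small
$\eps$. $\Box$

\end{document}
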